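\documentclass[a4paper, 12pt, abstract=true]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{bbm}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{fact}[definition]{Fact}
\newtheorem{remark}[definition]{Remark}
\newtheorem{corollary}[definition]{Corollary}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\nacc}{nacc}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
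\newcommand{\D}{\mathcal{D}}
\newcommand{\SN}{\mathcal{SN}}
\newcommand{\Mk}{\mathcal{M}_\kappa}
\newcommand{\bk}{\mathfrak{b}_\kappa}
\newcommand{\dk}{\mathfrak{d}_\kappa}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\res}{{\restriction}}
\newcommand{\cat}{{}^\frown}

\title{The Borel Conjecture on $2^\kappa$ for $\kappa$ Inaccessible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Borel Conjecture can hold at an inaccessible cardinal. If $\kappa$ is $(\kappa+2)$-strong and $|2^\kappa| \geq \kappa^{++}$, then in a Radin extension $\kappa$ is inaccessible and
\[
\forall X \subseteq 2^\kappa:\ X \text{ is strong measure zero if and only if } |X| \leq \kappa.
\]
The conjecture is also consistent with $\kappa$ being supercompact and $|2^\kappa|$ being arbitrarily large. Conversely, we show that an inaccessible cardinal alone does not suffice for its consistency, and that it implies the existence of $0^\sharp$ if $\kappa$ is weakly compact, if $\kappa$ is not Mahlo, or if GCH holds below $\kappa$.
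\end{abstract}

\section*{Introduction}

A set of reals has strong measure zero if it can be covered by intervals of any prescribed sequence of positive lengths. Borel \cite{borel} conjectured that only countable sets have this property. Sierpi\'nski \cite{sier} refuted the conjecture under CH, and Laver \cite{laver} proved that it is consistent.

Halko \cite{halko} carried the notion over to uncountable cardinals $\kappa = \kappa^{<\kappa}$.

\begin{definition*}
A set $X \subseteq 2^\kappa$ is \emph{strong measure zero} iff for every $f \in \kappa^\kappa$ there are $\eta_i \in 2^{f(i)}$, $i<\kappa$, with $X \subseteq \bigcup_{i<\kappa} [\eta_i]$.
\end{definition*}

The ideal $\SN$ of these sets contains every set of size at most $\kappa$, and the Borel Conjecture BC($\kappa$) asserts that it contains no others. Halko and Shelah \cite{hs} showed that BC($\kappa$) fails for successor cardinals $\kappa = \kappa^{<\kappa}$. Whether it can hold for an inaccessible $\kappa$ is asked in \cite{questions}. The closest earlier result is due to Chapman and Sch\"urz \cite{cs}. They iterate perfect tree forcings at an inaccessible $\kappa$ to obtain
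\[
|2^\kappa| = \kappa^{++} + \SN = [2^\kappa]^{\leq \kappa^+},
\]
and they leave BC($\kappa$) open. As they explain, Laver's method meets a serious obstacle here: Laver-like tree forcings on $\kappa^\kappa$ add $\kappa$-Cohen reals \cite{kklw}, and a $\kappa$-Cohen real makes the $\kappa$-reals of the ground model strong measure zero.

We answer the question by establishing the relative consistency of
\[
\text{ZFC} + \kappa \text{ is inaccessible} + \SN = [2^\kappa]^{\leq \kappa}.
\]
Our hypothesis is a $(\kappa+2)$-strong cardinal with $|2^\kappa| \geq \kappa^{++}$ (Theorem \ref{th: main}). The forcing does not change $|2^\kappa|$, and $\bk = \dk$ can be any regular cardinal in the interval $(\kappa^+, |2^\kappa|]$ (Theorem \ref{th: characteristics}). Starting from a supercompact cardinal, we can keep $\kappa$ supercompact (Theorem \ref{th: supercompact}).

In place of an iteration we force once with Radin forcing \cite{radin}, using a measure sequence whose length has cofinality at least $\kappa^{++}$. This forcing adds bounded subsets of $\kappa$, so the results of \cite{kklw} do not apply to it. The measures play the part of the stages in Laver's iteration. Any $\kappa^+$ many names for distinct $\kappa$-reals remain names for distinct $\kappa$-reals over a proper initial segment of the sequence. The next measure then adds a function $f$ for which no cover works.

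It is natural to ask whether, as in \cite{cs}, an inaccessible cardinal is enough. In Section \ref{sec: necessity} we show that it is not. If BC($\kappa$) holds and $0^\sharp$ does not exist, then $\kappa$ is Mahlo, $\kappa^+$ is inaccessible in $L$, $\kappa$ is not weakly compact, and GCH fails stationarily often below $\kappa$ (Theorem \ref{th: lower bound}). In particular, no ${<}\kappa$-closed forcing over $L$ produces BC($\kappa$). We do not determine the exact consistency strength, and we do not know whether BC($\kappa$) can hold at an inaccessible cardinal that is not Mahlo.

The use of long Radin forcing to destroy guessing principles goes back to Woodin's model for the failure of $\diamondsuit_\kappa$. It was developed by Ben-Neria \cite{bn} and by Ben-Neria and Zhang \cite{bz}, and our handling of names is close to theirs. Our models also satisfy $\cov(\Mk) < \bk$. We claim no priority for this inequality, since \cite{kklw} reports that Shelah obtained it by a different method.

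\section*{Notation and Basic Definitions}

Throughout, $\kappa$ is strongly inaccessible. For $\eta \in 2^{<\kappa}$ let $[\eta] := \{x \in 2^\kappa : \eta \subseteq x\}$. These sets generate the topology of $2^\kappa$, and $\Mk$ is the ideal of unions of $\kappa$ many nowhere dense sets. We write $f \leq^* g$ if $f(i) \leq g(i)$ for all sufficiently large $i < \kappa$. The unbounding and dominating numbers of $(\kappa^\kappa, \leq^*)$ are $\bk$ and $\dk$.

For a set of ordinals $C$ let $\acc(C) := \{\delta \in C : \delta = \sup(C \cap \delta) > 0\}$ and $\nacc(C) := C \setminus \acc(C)$. In forcing, $q \leq p$ means that $q$ is stronger than $p$.

An \emph{$f$-sequence} is a sequence $(\eta_i)_{i<\kappa}$ with $\eta_i \in 2^{f(i)}$. It \emph{captures} $x$ if $x \in [\eta_i]$ for unboundedly many $i$. If $X \in \SN$, then for every $f$ a single $f$-sequence captures all elements of $X$. To see this, split $\kappa$ into $\kappa$ many sets of size $\kappa$ and cover $X$ once with the indices from each of them (cf.\ \cite{cs}).

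\section{Radin Forcing}

We recall the forcing and its standard properties. References for the facts quoted in this section are \cite[Section 5]{gitik} and \cite{cummings}.

Let $j : V \to M$ be elementary with $M$ transitive and critical point $\kappa$. Define $u_j(0) := \kappa$ and, for $\tau > 0$ and as long as $u_j \res \tau \in j(V_\kappa)$,
\[
u_j(\tau) := \{A \subseteq V_\kappa : u_j \res \tau \in j(A)\}.
\]
A \emph{measure sequence} is a nonempty initial segment $w$ of some $u_j$, and $j$ is then a \emph{constructing embedding} for $w$. We write $\kappa_w := w(0)$ and
\[
\F(w) := \{A \subseteq V_{\kappa_w} : A \in w(\tau) \text{ whenever } 0 < \tau < \lh(w)\}.
\]
We write $w \prec v$ for $w \in V_{\kappa_v}$; this relation is transitive. Let $\U_0$ be the class of measure sequences, $\U_{n+1} := \{w \in \U_n : \U_n \cap V_{\kappa_w} \in \F(w)\}$ and $\U := \bigcap_{n<\omega} \U_n$. The class $\U$ is closed under nonempty initial segments, and $\U \cap V_{\kappa_w} \in \F(w)$ for $w \in \U$.

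Call $j$ a \emph{$(\kappa+2)$-strong embedding} if $V_{\kappa+2} \subseteq M$ and ${}^\kappa M \subseteq M$. Every $(\kappa+2)$-strong cardinal is the critical point of such an embedding.

\begin{fact} \label{fact: existence}
If $j$ is a $(\kappa+2)$-strong embedding and $0 < \ell < |2^\kappa|^+$, then $u_j \res \ell$ is defined and belongs to $\U$.
\end{fact}

For the rest of the section let $u \in \U$ with $\kappa_u = \kappa$ and $\lh(u) > 1$. The next fact is immediate from $j(A) \cap V_\kappa = A$ for $A \subseteq V_\kappa$.

\begin{fact} \label{fact: filter}
$\F(u)$ is a ${<}\kappa$-complete filter with the following properties.
\begin{enumerate}[(a)]
\item If $B_a \in \F(u)$ for all $a \in V_\kappa$, then $\{v \in \U \cap V_\kappa : \forall a \in V_{\kappa_v}\ v \in B_a\} \in \F(u)$.
\item If $B \in \F(u)$, then $\{v \in \U \cap B : B \cap V_{\kappa_v} \in \F(v)\} \in \F(u)$.
\end{enumerate}
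\end{fact}

\begin{definition}
For $w \in \U$, a condition in $\R_w$ is a sequence $p = \langle (w_0, A_0), \dots, (w_n, A_n) \rangle$ with $w_n = w$ such that
\begin{itemize}
\item $w_i \in \U$, $A_i \in \F(w_i)$ and $A_i \subseteq \U$, where $A_i = \emptyset$ if $\lh(w_i) = 1$,
\item for $i<n$ we have $w_i \prec w_{i+1}$, and $w_i \prec v$ for all $v \in A_{i+1}$.
\end{itemize}
A condition $\langle (v_0, B_0), \dots, (v_m, B_m) \rangle$ extends $p$ iff every $w_i$ occurs among the $v_k$ and the following holds for each $k$: if $i$ is least with $\kappa_{v_k} \leq \kappa_{w_i}$, then $B_k \subseteq A_i$, and $v_k = w_i$ or $v_k \in A_i$. The extension is \emph{direct} if $m = n$.
\end{definition}

We write conditions of $\R_u$ as $s \cat (u, A)$ and call $s \in V_\kappa$ the \emph{stem}. A nonempty stem is itself a condition in some $\R_w$, which gives a meaning to $t \leq s$ for stems; we also let $\emptyset \leq \emptyset$. For $\lh(w) > 1$ the weakest condition of $\R_w$ is $\one_w := \langle (w, \U \cap V_{\kappa_w}) \rangle$. For a generic filter $G \subseteq \R_u$, let $\mathrm{MS}_G$ be the set of measure sequences occurring in the stems of conditions in $G$.

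\begin{fact} \label{fact: radin}
\leavevmode
\begin{enumerate}[(a)]
\item $\R_u$ has size $|2^\kappa|$ and satisfies the $\kappa^+$-c.c. Thus it preserves cardinals and cofinalities above $\kappa$, as well as the value of $|2^\kappa|$.
\item (Prikry property) For every condition $p$ and every statement of the forcing language, some direct extension of $p$ decides the statement.
\item If $\lh(w) > 1$ and $\one_w \cat (u, B)$ is a condition, then concatenation is an isomorphism from $\R_w \times \{q \in \R_u : q \leq \langle (u,B) \rangle\}$ onto the set of its extensions.
\item If $\cf(\lh(u)) > \kappa$, then $\kappa$ remains inaccessible after forcing with $\R_u$.
\end{enumerate}
\end{fact}

We use (c) to regard $\R_w$-names as $\R_u$-names below $\one_w \cat (u,B)$. The following consequence is well known.

\begin{lemma} \label{lem: lower part}
Let $w \in \U \cap V_\kappa$ with $\lh(w) > 1$, let $A \in \F(u)$, and let $\dot{x}$ be an $\R_u$-name for a subset of some $\gamma < \kappa$. Then there are $B \subseteq A$ and an $\R_w$-name $\dot{y}$ such that $\one_w \cat (u, B) \Vdash \dot{x} = \dot{y}$.
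\end{lemma}

\begin{proof}
We may assume that $\one_w \cat (u, A)$ is a condition. Let $\mathbb{Q}$ be the set of extensions of $\langle (u,A) \rangle$. For $\alpha < \gamma$ and $r \in \R_w$, let $\psi_{\alpha, r}$ state that some $q$ in the $\mathbb{Q}$-generic filter satisfies $r \cat q \Vdash \alpha \in \dot{x}$. There are fewer than $\kappa$ such statements. By the Prikry property and the completeness of $\F(u)$, a single condition $\langle (u,B) \rangle$ decides all of them. Let $\dot{y}$ consist of the pairs $(\check{\alpha}, r)$ for which $\psi_{\alpha, r}$ is decided positively.
\end{proof}

\begin{definition}
An ordinal $0 < \tau < \lh(u)$ is a \emph{repeat point} of $u$ iff every $A \in u(\tau)$ belongs to $u(\sigma)$ for some $0 < \sigma < \tau$. Equivalently, $\F(u \res \tau) \subseteq u(\tau)$.
\end{definition}

These are the weak repeat points of \cite{bz}, where the coding used in Lemma \ref{lem: no repeat} also appears.

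\begin{lemma} \label{lem: type}
If $0 < \tau < \lh(u)$ is not a repeat point, then there is a set $T_\tau \subseteq \U$ that belongs to $u(\tau)$ and to no other measure of $u$.
\end{lemma}

\begin{proof}
Take $A \in u(\tau)$ that belongs to no earlier measure, and let
\[
T_\tau := \{w \in \U \cap A : A \cap V_{\kappa_w} \notin w(\beta) \text{ for all } 0 < \beta < \lh(w)\}.
\]
Then $T_\tau \in u(\sigma)$ iff $u \res \sigma \in j(T_\tau)$ iff $\sigma$ is the least index with $A \in u(\sigma)$.
\end{proof}

\begin{lemma} \label{lem: no repeat}
If $j$ is a $(\kappa+2)$-strong embedding, then $u_j$ has no repeat point below $|2^\kappa|$.
\end{lemma}

\begin{proof}
Fix surjections $e_\alpha : \mathcal{P}(\alpha) \to |2^\alpha|$ for $\alpha < \kappa$. Given $0 < \tau < |2^\kappa|$, choose $a \subseteq \kappa$ with $j(e)_\kappa(a) = \tau$. The set $\{w \in \U \cap V_\kappa : \lh(w) = e_{\kappa_w}(a \cap \kappa_w)\}$ belongs to $u_j(\sigma)$ iff $\sigma = \tau$.
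\end{proof}

\section{Reflection} \label{sec: reflection}

In this section and the next two, we fix $u \in \U$ with $\kappa_u = \kappa$ such that
\[
u \text{ has no repeat points} \quad \text{and} \quad \mu := \cf(\lh(u)) > \kappa.
\]
We also fix a constructing embedding $j : V \to M$, sets $T_\tau$ as in Lemma \ref{lem: type}, and a generic filter $G \subseteq \R_u$. The letters $\sigma, \tau$ now range over ordinals in the interval $[2, \lh(u))$.

Our first aim is to show that every dense subset of $\R_u$ is already predense for a proper initial segment of $u$. This rests on a partition argument of the kind used for the strong Prikry property.

\begin{lemma} \label{lem: partition}
Let $Q$ be a set of finite $\prec$-increasing sequences from $\U \cap V_\kappa$. If $Q \cap B^{<\omega} \neq \emptyset$ for all $B \in \F(u)$, then there is a $\sigma$ such that $Q \cap B^{<\omega} \neq \emptyset$ for all $B \in \F(u \res \sigma)$.
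\end{lemma}

\begin{proof}
Let $Q_0 := Q$. Let $Q_{n+1}$ be the set of finite sequences $a \in V_\kappa$ for which
\[
S_{a,n} := \{v : a \cat v \in Q_n\}
\]
belongs to some measure of $u$. For each such pair $(a,n)$ choose one such measure. As $\mu > \kappa$, there is a $\sigma$ above the indices of all chosen measures.

Suppose that $\emptyset \in Q_n$ for some $n$, and let $B \in \F(u \res \sigma)$. Then $B$ meets $S_{a,k}$ whenever $a \in Q_{k+1}$. So we can successively choose $v_0, \dots, v_{n-1} \in B$ with $\langle v_0, \dots, v_{k-1} \rangle \in Q_{n-k}$ for all $k \leq n$. The final sequence lies in $Q$, as required.

Suppose instead that $\emptyset$ belongs to no $Q_n$. If $a \notin Q_{n+1}$, then the complement of $S_{a,n}$ is in $\F(u)$. By Fact \ref{fact: filter}(a), the set
\[
B := \{v \in \U \cap V_\kappa : a \cat v \notin Q_n \text{ for all } n<\omega \text{ and all finite sequences } a \in V_{\kappa_v} \setminus Q_{n+1}\}
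\]
is in $\F(u)$. By induction on its length, a $\prec$-increasing sequence from $B$ belongs to no $Q_n$. Hence $Q \cap B^{<\omega} = \emptyset$, contrary to the assumption.
\end{proof}

\begin{definition}
For $p = s \cat (u, A) \in \R_u$ let $p^\tau := s \cat (u \res \tau, A) \in \R_{u \res \tau}$. We say that $\tau$ \emph{reflects} $\D \subseteq \R_u$ iff $\{p^\tau : p \in \D\}$ is predense in $\R_{u \res \tau}$.
\end{definition}

\begin{lemma} \label{lem: reflection}
Every dense $\D \subseteq \R_u$ is reflected by all sufficiently large $\tau < \lh(u)$.
\end{lemma}

\begin{proof}
For a stem $s$, let $Q_s$ be the set of sequences $\langle v_0, \dots, v_{m-1} \rangle$, $m \geq 0$, for which $\D$ contains a condition of the form
\[
p = t \cat \langle (v_0, B_0), \dots, (v_{m-1}, B_{m-1}), (u, A) \rangle \quad \text{with } t \leq s. \tag{$*$}
\]
Since $\D$ is dense, $Q_s \cap B^{<\omega} \neq \emptyset$ for every $B \in \F(u)$. Lemma \ref{lem: partition} yields an ordinal $\sigma_s$. There are only $\kappa$ many stems, so $\sigma := \sup_s \sigma_s < \lh(u)$.

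Let $\tau \geq \sigma$ and $r = s \cat (u \res \tau, B) \in \R_{u \res \tau}$. By Fact \ref{fact: filter}(b),
\[
B' := \{v \in B : B \cap V_{\kappa_v} \in \F(v)\} \in \F(u \res \tau) \subseteq \F(u \res \sigma_s).
\]
So some $p \in \D$ has the form $(*)$ with all $v_k \in B'$. Then
\[
t \cat \langle (v_0, B_0 \cap B), \dots, (v_{m-1}, B_{m-1} \cap B), (u \res \tau, A \cap B) \rangle
\]
is a common extension of $r$ and $p^\tau$.
\end{proof}

In $M$, the sequence $u \res \tau$ belongs to $j(\U \cap V_\kappa)$ and can therefore occur in conditions of $j(\R_u)$. Since $V_{\kappa+1} \subseteq M$, the forcing $\R_{u \res \tau}$ is the same in $M$ as in $V$. All statements about forcing with $j(\R_u)$ are understood in $M$.

\begin{lemma} \label{lem: meeting}
Suppose that $\tau$ reflects $\D$, that $r \in \R_{u \res \tau}$, and that $r \cat (j(u), B) \in j(\R_u)$. Then there are $r' \leq r$, $B' \subseteq B$ and $p \in \D$ with $r' \cat (j(u), B') \leq j(p)$.
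\end{lemma}

\begin{proof}
Choose $p = s \cat (u, A) \in \D$ and $r' \leq r, p^\tau$, and put $B' := B \cap j(A)$. We have $j(p) = s \cat (j(u), j(A))$ and $A \subseteq j(A)$. Moreover $u \res \tau \in j(A)$, because $A \in u(\tau)$. Hence $r' \cat (j(u), B') \leq j(p)$.
\end{proof}

In $V[G]$ define
\[
D_\tau := \{\kappa_w : w \in \mathrm{MS}_G \cap T_\tau\} \quad \text{and} \quad f_\tau(i) := \min(D_\tau \setminus (i+1)).
\]
By Fact \ref{fact: filter}(b), every condition can be extended by adding an arbitrarily high element of $T_\tau$ to its stem. So $D_\tau$ is unbounded in $\kappa$ and $f_\tau \in \kappa^\kappa$. The next lemma shows that the eventual behaviour of the points of $D_\tau$ is governed by the single measure $u(\tau)$.

\begin{lemma}[Transfer] \label{lem: transfer}
Let $\varphi$ be a formula and $\dot{z}$ an $\R_u$-name. Suppose that for some $B$,
\[
\one_{u \res \tau} \cat (j(u), B) \Vdash_{j(\R_u)} \varphi(\kappa, j(\dot{z})).
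\]
Then $\R_u$ forces that $\varphi(\delta, \dot{z})$ holds for all sufficiently large $\delta \in \dot{D}_\tau$.
\end{lemma}

\begin{proof}
Let $E$ be the set of $w \in \U \cap V_\kappa$ with $\lh(w) > 1$ for which there is a $B_w$ such that $\one_w \cat (u, B_w) \Vdash \varphi(\kappa_w, \dot{z})$. By assumption $u \res \tau \in j(E)$, that is, $E \in u(\tau)$. Given a condition $s \cat (u, A)$, let $A^*$ be the set of all $v \in A$ such that
\begin{enumerate}[(i)]
\item $v \notin T_\tau \setminus E$, and
\item $v \in B_w$ for all $w \in E$ with $w \prec v$.
\end{enumerate}
The set $T_\tau \setminus E$ belongs to no measure of $u$. Together with Fact \ref{fact: filter}(a), this gives $A^* \in \F(u)$.

Suppose that $q \leq s \cat (u, A^*)$ and that $w \in T_\tau$ occurs in the stem of $q$ above $s$. Then $w \in A^*$, so $w \in E$ by (i). Every measure sequence in the stem of $q$ after $w$, and every element of a measure one set of $q$ after $w$, is some $v \in A^*$ with $w \prec v$. By (ii) all of them lie in $B_w$. Hence $q \leq \one_w \cat (u, B_w)$ and $q \Vdash \varphi(\kappa_w, \dot{z})$. So $s \cat (u, A^*)$ forces $\varphi(\delta, \dot{z})$ for all $\delta \in \dot{D}_\tau$ above $s$.
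\end{proof}

\section{The Borel Conjecture}

The following lemma is the core of the proof.

\begin{lemma} \label{lem: key}
Let $(\dot{x}_\xi)_{\xi < \theta}$ be $\R_u$-names that are forced to be pairwise distinct elements of $2^\kappa$. Suppose that $\tau$ reflects each of the dense sets
\[
\D_{\xi, \zeta} := \{p \in \R_u : \exists \alpha < \kappa\ \ p \Vdash \dot{x}_\xi(\alpha) \neq \dot{x}_\zeta(\alpha)\}, \qquad \xi < \zeta < \theta.
\]
Let $\dot{y}$ be a name for a sequence $(y_i)_{i<\kappa}$ in $2^\kappa$. Then there is a set $Z \subseteq \theta$ of size at most $\kappa$ such that for every $\xi \in \theta \setminus Z$,
\[
\Vdash_{\R_u} \text{for all sufficiently large } \delta \in \dot{D}_\tau \text{ and all } i < \delta:\ \dot{x}_\xi \res \delta \neq \dot{y}_i \res \delta.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem: lower part} in $M$ to the forcing $j(\R_u)$, with $w = u \res \tau$ and $\gamma = \kappa$. For each $\xi < \theta$ we obtain a set $B_\xi$ and an $\R_{u \res \tau}$-name $\dot{a}_\xi$ with
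\[
\one_{u \res \tau} \cat (j(u), B_\xi) \Vdash j(\dot{x}_\xi) \res \kappa = \dot{a}_\xi.
\]
Coding $\kappa \times \kappa$ by $\kappa$, we likewise obtain a set $B$ and an $\R_{u \res \tau}$-name $\dot{b}$ with
\[
\one_{u \res \tau} \cat (j(u), B) \Vdash \forall i < \kappa:\ j(\dot{y})_i \res \kappa = \dot{b}_i.
\]

We claim that $\R_{u \res \tau}$ forces $\dot{a}_\xi \neq \dot{a}_\zeta$ whenever $\xi < \zeta$. Let $r \in \R_{u \res \tau}$. Lemma \ref{lem: meeting} gives $r' \leq r$, $B' \subseteq B_\xi \cap B_\zeta$ and $p \in \D_{\xi, \zeta}$ with $r' \cat (j(u), B') \leq j(p)$. Let $\alpha < \kappa$ witness $p \in \D_{\xi, \zeta}$. By elementarity, $j(p)$ forces $j(\dot{x}_\xi)(\alpha) \neq j(\dot{x}_\zeta)(\alpha)$. Thus $r' \cat (j(u), B')$ forces $\dot{a}_\xi(\alpha) \neq \dot{a}_\zeta(\alpha)$. These are $\R_{u \res \tau}$-names, so $r'$ already forces this inequality, and the claim follows.

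Now work in $V$. For $i < \kappa$ let
\[
Z_i := \{\xi < \theta : \exists r \in \R_{u \res \tau}\ \ r \Vdash \dot{a}_\xi = \dot{b}_i\}.
\]
By the claim, conditions witnessing that different ordinals belong to $Z_i$ are incompatible. As $\R_{u \res \tau}$ has the $\kappa^+$-c.c., we have $|Z_i| \leq \kappa$. Put $Z := \bigcup_{i<\kappa} Z_i$.

If $\xi \notin Z$, then $\R_{u \res \tau}$ forces $\dot{a}_\xi \neq \dot{b}_i$ for all $i < \kappa$. By absoluteness it does so over $M$ as well. Therefore
\[
\one_{u \res \tau} \cat (j(u), B_\xi \cap B) \Vdash \forall i < \kappa:\ j(\dot{x}_\xi) \res \kappa \neq j(\dot{y})_i \res \kappa,
\]
and Lemma \ref{lem: transfer} finishes the proof.
\end{proof}

\begin{corollary} \label{cor: capture}
In $V[G]$, let $X \subseteq 2^\kappa$ satisfy $|X| < \mu$ or $X = 2^\kappa \cap V$. Then there is a $\tau$ such that every $f_\tau$-sequence captures at most $\kappa$ many elements of $X$.
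\end{corollary}

\begin{proof}
Choose names $(\dot{x}_\xi)_{\xi < \theta}$ for an injective enumeration of $X$. By mixing them with ground model $\kappa$-reals, we may assume that the weakest condition forces them to be distinct elements of $2^\kappa$. If $\theta < \mu$, then there are fewer than $\mu$ sets $\D_{\xi, \zeta}$, so by Lemma \ref{lem: reflection} a single $\tau$ reflects all of them. If $X = 2^\kappa \cap V$, use check names. Then $\D_{\xi, \zeta} = \R_u$, and every $\tau$ reflects it.

Given an $f_\tau$-sequence $(\eta_i)_{i<\kappa}$ in $V[G]$, extend each $\eta_i$ by zeros to some $y_i \in 2^\kappa$. Let $Z$ be given by Lemma \ref{lem: key} for a name of $(y_i)_{i<\kappa}$. If $x_\xi \in [\eta_i]$, then $\delta := f_\tau(i)$ satisfies $\delta \in D_\tau$, $i < \delta$ and $x_\xi \res \delta = y_i \res \delta$. For $\xi \notin Z$ this happens for only boundedly many $i$.
\end{proof}

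\begin{theorem} \label{th: main}
If $u \in \U$ has no repeat points, $\kappa_u = \kappa$ and $\cf(\lh(u)) \geq \kappa^{++}$, then
\[
V^{\R_u} \models \kappa \text{ is inaccessible} + \SN = [2^\kappa]^{\leq \kappa}.
\]
Such a $u$ exists whenever $\kappa$ is $(\kappa+2)$-strong and $|2^\kappa| \geq \kappa^{++}$.
\end{theorem}

\begin{proof}
By Fact \ref{fact: radin}, $\kappa$ remains inaccessible and $\kappa^+$ is preserved. If BC($\kappa$) failed in $V[G]$, there would be an $X \in \SN$ of size exactly $\kappa^+ < \mu$. For every $\tau$, some $f_\tau$-sequence would capture all elements of $X$, contradicting Corollary \ref{cor: capture}.

For the last sentence, take a $(\kappa+2)$-strong embedding $j$ and let $u := u_j \res \kappa^{++}$. By Fact \ref{fact: existence} and Lemma \ref{lem: no repeat}, $u$ is as required.
\end{proof}

\begin{remark} \label{rem: hypothesis}
The hypothesis is consistent relative to a supercompact cardinal. Make the supercompactness of $\kappa$ indestructible by ${<}\kappa$-directed closed forcing \cite{laver78}, and add $\lambda$ many $\kappa$-Cohen reals, where $\lambda^{\kappa^+} = \lambda$. Then $\kappa$ is still supercompact and $|2^\kappa| = |2^{\kappa^+}| = \lambda$. In particular, BC($\kappa$) puts no upper bound on $|2^\kappa|$.
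\end{remark}

\section{Cardinal Characteristics}

We now show that the assumption on the cofinality in Theorem \ref{th: main} is optimal, and we compute some cardinal characteristics of $V[G]$. The first lemma is essentially Ben-Neria's description of the clubs in a Radin extension \cite{bn}.

\begin{lemma} \label{lem: scale}
$V[G] \models \bk = \dk = \mu$.
\end{lemma}

\begin{proof}
It suffices to show that every $g \in \kappa^\kappa \cap V[G]$ satisfies $g \leq^* f_\tau$ for all sufficiently large $\tau$. Let $\dot{g}$ be a name for $g$ that is forced to lie in $\kappa^\kappa$. Let $\D_i$ be the set of conditions deciding $\dot{g}(i)$. Every sufficiently large $\tau$ reflects all $\D_i$, $i<\kappa$; fix such a $\tau$.

By Lemma \ref{lem: lower part} in $M$, some condition $\one_{u \res \tau} \cat (j(u), B)$ forces the set $\{i < \kappa : j(\dot{g})(i) < \kappa\}$ to equal an $\R_{u \res \tau}$-name $\dot{a}$. If $p \in \D_i$, then $j(p) \Vdash j(\dot{g})(i) < \kappa$. So by Lemma \ref{lem: meeting}, densely many conditions of $\R_{u \res \tau}$ force $i \in \dot{a}$. Thus $\one_{u \res \tau} \cat (j(u), B)$ forces that $\kappa$ is closed under $j(\dot{g})$. By Lemma \ref{lem: transfer}, all sufficiently large $\delta \in D_\tau$ are closed under $g$. Hence $g \leq^* f_\tau$.
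\end{proof}

\begin{lemma} \label{lem: meagre}
$V[G] \models \cov(\Mk) = \kappa^+ + \non(\Mk) = |2^\kappa|$.
\end{lemma}

\begin{proof}
Take $\tau$ as in Corollary \ref{cor: capture} for $X = 2^\kappa \cap V$. Cut $\kappa$ into consecutive intervals of lengths $f_\tau(i)$, $i<\kappa$. This identifies each $z \in 2^\kappa$ with an $f_\tau$-sequence. For every $x$, the set $N_x$ of those $z$ which do not capture $x$ is in $\Mk$. Each $z$ lies in $N_x$ for all but at most $\kappa$ many $x \in X$. So any $\kappa^+$ of the sets $N_x$, $x \in X$, cover $2^\kappa$, while $\kappa$ many meagre sets never do. Since $|X| = |2^\kappa|$, every set of size less than $|2^\kappa|$ is contained in some $N_x$.
\end{proof}

The next lemma is a theorem of ZFC. Its proof is Rothberger's classical construction of a concentrated set.

\begin{lemma} \label{lem: b}
If $\bk = \kappa^+$, then BC($\kappa$) fails.
\end{lemma}

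\begin{proof}
Let $(g_\xi)_{\xi < \kappa^+}$ be $\leq^*$-increasing and unbounded. Let $x_\xi$ be the characteristic function of the club of closure points of $g_\xi$, and let $n_\xi(\alpha)$ be the least such point above $\alpha$. Then $g_\xi \leq n_\xi$. So for each $h \in \kappa^\kappa$, at most $\kappa$ many $\xi$ satisfy $n_\xi \leq h$. In particular, $X := \{x_\xi : \xi < \kappa^+\}$ has size $\kappa^+$.

Given $f$, enumerate $2^{<\kappa}$ as $(t_i)_{i<\kappa}$. Extend $t_i$ by zeros and let $\eta_{2i}$ be the restriction of the result to $f(2i)$. Put $h(\alpha) := \sup\{f(2i) : \dom(t_i) = \alpha+1\} < \kappa$. If $n_\xi(\alpha) > h(\alpha)$ for some $\alpha$, then $x_\xi \in [\eta_{2i}]$, where $t_i = x_\xi \res (\alpha+1)$. At most $\kappa$ many points of $X$ remain, and we cover them using the odd indices.
\end{proof}

Applying these lemmas and Theorem \ref{th: main} to $u = u_j \res \mu$, we obtain the following.

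\begin{theorem} \label{th: characteristics}
Let $\kappa$ be $(\kappa+2)$-strong and let $\mu$ be regular with $\kappa^+ \leq \mu \leq |2^\kappa|$. There is a Radin extension with the same value of $|2^\kappa|$ in which $\kappa$ is inaccessible and
\[
\cov(\Mk) = \kappa^+, \qquad \bk = \dk = \mu, \qquad \non(\Mk) = |2^\kappa|.
\]
In this extension BC($\kappa$) holds if and only if $\mu > \kappa^+$.
\end{theorem}

\section{Preserving Supercompactness}

Repeat points are the usual means of preserving large cardinals under Radin forcing, an idea due to Mitchell \cite{mitchell} and to Cummings and Woodin (see \cite{gitik, bz}). Theorem \ref{th: main} requires a sequence without repeat points. We reconcile the two demands by cutting $u_j$ exactly at its first repeat point.

\begin{lemma} \label{lem: first repeat}
Let $j : V \to M$ be a $(\kappa+2)$-strong embedding. Then $u_j$ has a repeat point below $|2^\kappa|^+$. If $|2^\kappa| = |2^{\kappa^+}|$, then its least repeat point $\rho$ has cofinality at least $\kappa^{++}$.
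\end{lemma}

\begin{proof}
For each $\tau$ that is not a repeat point, choose $A_\tau \in u_j(\tau)$ belonging to no earlier measure. These sets are pairwise distinct, which proves the first assertion.

Suppose that $|2^\kappa| = |2^{\kappa^+}|$ and that $I \subseteq \rho \setminus \{0\}$ has size at most $\kappa^+$ with $\sup_{\tau \in I} (\tau+1) = \rho$. Put $\mathcal{X} := \{A_\tau : \tau \in I\}$. Then
\[
\mathcal{X} \subseteq \bigcup_{0 < \beta < \sigma} u_j(\beta) \iff \sigma \geq \rho.
\]
For $\alpha < \kappa$ fix a map $e_\alpha : V_{\alpha+1} \to [V_{\alpha+1}]^{\leq \alpha^+}$ which is onto whenever this is possible. Since $V_{\kappa+2} \subseteq M$, the model $M$ computes $[V_{\kappa+1}]^{\leq \kappa^+}$ correctly and contains a surjection from $V_{\kappa+1}$ onto it. Hence $\mathcal{X} = j(e)_\kappa(a)$ for some $a \subseteq V_\kappa$. The set
\[
\Big\{w \in \U \cap V_\kappa : e_{\kappa_w}(a \cap V_{\kappa_w}) \subseteq \bigcup_{0 < \beta < \lh(w)} w(\beta)\Big\}
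\]
belongs to $u_j(\sigma)$ iff $\sigma \geq \rho$. So $\rho$ is not a repeat point, a contradiction.
\end{proof}

\begin{theorem} \label{th: supercompact}
If $\kappa$ is supercompact and $|2^\kappa| = |2^{\kappa^+}|$, then for some $u \in \U$,
\[
V^{\R_u} \models \kappa \text{ is supercompact} + \SN = [2^\kappa]^{\leq \kappa}.
\]
\end{theorem}

\begin{proof}
Fix a cardinal $\lambda \geq \kappa$ and let $\theta := |2^{\lambda^\kappa}|$. Take $j : V \to M$ with critical point $\kappa$, $j(\kappa) > \theta$ and ${}^\theta M \subseteq M$. Let $\rho$ be the least repeat point of $u_j$ and $u := u_j \res \rho$. By Lemma \ref{lem: first repeat} and Theorem \ref{th: main}, $\R_u$ forces BC($\kappa$). We show that it also forces $\kappa$ to be $\lambda$-supercompact.

Since $\rho$ is a repeat point, $u \in j(A)$ for every $A \in \F(u)$. In particular $u \in j(\U \cap V_\kappa)$. The family $j''\F(u)$ lies in $M$ and has size less than $j(\kappa)$ there. So its intersection $B_0$ belongs to $j(\F(u))$.

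By Fact \ref{fact: radin}(a), there is a list $(\dot{Y}_\gamma)_{\gamma < \theta}$ of names that represents all subsets of $\mathcal{P}_\kappa(\lambda)$ in the extension. The sequence $(j(\dot{Y}_\gamma))_{\gamma < \theta}$ and the set $j''\lambda$ are in $M$. By Lemma \ref{lem: lower part} in $M$, there are $B \subseteq B_0$ and an $\R_u$-name $\dot{a}$ with
\[
\one_u \cat (j(u), B) \Vdash \{\gamma < \theta : j''\lambda \in j(\dot{Y}_\gamma)\} = \dot{a}.
\]
For every $p \in \R_u$ we have $p \cat (j(u), B) \leq j(p)$.

Let $G \subseteq \R_u$ be generic over $V$, and let $H$ be generic over $V[G]$ for the part of $j(\R_u)$ below $\langle (j(u), B) \rangle$. By Fact \ref{fact: radin}(c), $G \times H$ generates a filter $K \subseteq j(\R_u)$ that is generic over $M$, and $j''G \subseteq K$. Thus $j$ lifts to $j : V[G] \to M[K]$. The derived ultrafilter is
\[
\{Y \in V[G] : Y \subseteq \mathcal{P}_\kappa(\lambda)^{V[G]} \text{ and } j''\lambda \in j(Y)\} = \{\dot{Y}_\gamma^G : \gamma \in \dot{a}^G\}.
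\]
It belongs to $V[G]$, and so it is a normal fine measure on $\mathcal{P}_\kappa(\lambda)$ there.

Finally, the measure sequences on $\kappa$ of length less than $|2^\kappa|^+$ form a set. Hence the same $u$ arises for a proper class of cardinals $\lambda$, and this $u$ is as required.
\end{proof}

By Remark \ref{rem: hypothesis}, the existence of a supercompact cardinal is therefore equiconsistent with the existence of a supercompact $\kappa$ satisfying BC($\kappa$).

\section{The Necessity of Large Cardinals} \label{sec: necessity}

In this section $\kappa$ is an arbitrary inaccessible cardinal. We use the following classical results (see \cite{jech}).

\begin{fact} \label{fact: sharp}
Assume that $0^\sharp$ does not exist.
\begin{enumerate}[(a)]
\item (Jensen) Every singular cardinal is singular in $L$, and $|2^\delta| = \delta^+$ for every singular strong limit cardinal $\delta$.
\item (Kunen) There is no nontrivial elementary embedding $L \to L$, and $(\kappa^+)^L = \kappa^+$ if $\kappa$ is weakly compact.
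\end{enumerate}
\end{fact}

Our strong measure zero sets will come from guessing initial segments on sparse sets of cardinals. Let $\langle \cdot, \cdot \rangle$ be G\"odel's pairing function, under which all infinite cardinals are closed.

\begin{definition}
A set $D \subseteq \kappa$ of infinite cardinals is \emph{thin} iff there is an injective function $r$ on $D$ with $r(\delta) < \delta$ for all $\delta \in D$.
\end{definition}

\begin{fact} \label{fact: thin}
\leavevmode
\begin{enumerate}[(a)]
\item If $C \subseteq \kappa$ is a set of infinite cardinals, then $\nacc(C)$ is thin.
\item Let $I \subseteq \kappa$. If $D_t \subseteq \kappa \setminus (t+1)$ is thin for each $t \in I$, then $\bigcup_{t \in I} D_t$ is thin. In particular, finite unions of thin sets are thin.
\end{enumerate}
\end{fact}

For (a) use $r(\delta) = \otp(C \cap \delta)$. For (b) use $r(\delta) = \langle t, r_t(\delta) \rangle$, where $t$ is least with $\delta \in D_t$ and $r_t$ witnesses that $D_t$ is thin.

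\begin{lemma} \label{lem: criterion}
Let $X \subseteq 2^\kappa$, and let $A_\delta \subseteq 2^\delta$ have size at most $\delta$ for all infinite cardinals $\delta < \kappa$. Suppose that every club contains a thin set $D$ such that for each $x \in X$ there is a $\delta \in D$ with $x \res \delta \in A_\delta$. Then $X \in \SN$.
\end{lemma}

\begin{proof}
Given $f$, take such a $D$ inside the club of closure points of $f$, with witness $r$. We may assume that $A_\delta = \{a^\delta_k : k < \delta\}$. For $\delta \in D$, $k < \delta$ and $i = \langle r(\delta), k \rangle$ we have $f(i) < \delta$, and we set $\eta_i := a^\delta_k \res f(i)$. No index is used twice, and the sets $[\eta_i]$ cover $X$.
\end{proof}

The next proof uses the guessing sets from Jensen's proof of $\diamondsuit^*$ in $L$.

\begin{lemma} \label{lem: successor}
If BC($\kappa$) holds and $0^\sharp$ does not exist, then $\kappa^+$ is inaccessible in $L$.
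\end{lemma}

\begin{proof}
Otherwise $\kappa^+$ is a successor cardinal in $L$, so there is an $A \subseteq \kappa$ with $(\kappa^+)^{L[A]} = \kappa^+$. Take $X \subseteq 2^\kappa \cap L[A]$ of size $\kappa^+$. For a singular cardinal $\delta < \kappa$, let $\beta(\delta) < \delta^+$ be least such that $L_{\beta(\delta)}$ contains a cofinal map from a smaller ordinal into $\delta$. Put $A_\delta := 2^\delta \cap L_{\beta(\delta)}[A \cap \delta]$.

Let $x \in X$, and choose a regular $\theta > \kappa$ with $x \in L_\theta[A]$. For all $\delta$ in a club $C_x$, the Skolem hull of $\delta \cup \{x, \kappa\}$ in $(L_\theta[A], \in, A)$ meets $\kappa$ in $\delta$. Its transitive collapse is some $L_{\bar\theta}[A \cap \delta]$ which contains $x \res \delta$ and in which $\delta$ is regular. If $\delta$ is a singular cardinal, it follows that $\bar\theta < \beta(\delta)$, and so $x \res \delta \in A_\delta$.

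By Lemma \ref{lem: b} we have $\bk > \kappa^+$. Hence every club contains a club $K$ of infinite cardinals such that $K \setminus C_x$ is bounded for all $x \in X$. The set $\nacc(\acc(K))$ is thin and unbounded, and it consists of singular cardinals. So $X \in \SN$ by Lemma \ref{lem: criterion}, contradicting BC($\kappa$).
\end{proof}

To go further we use a weak form of $\square(\kappa)$, which demands coherence only at inaccessible cardinals.

\begin{definition}
Let $E \subseteq \kappa$ be a club of uncountable strong limit cardinals. A \emph{system on $E$} is a sequence $(C_\delta)_{\delta \in E}$ such that
\begin{itemize}
\item $C_\delta \subseteq E \cap \delta$ is closed in $\delta$, and
\item if $\gamma \in \acc(E)$ is inaccessible, then $C_\gamma$ is unbounded in $\gamma$ and $C_\delta = C_\gamma \cap \delta$ for all $\delta \in \acc(C_\gamma)$.
\end{itemize}
The system is \emph{nontrivial} iff for every club $K \subseteq E$ there is a $\delta \in \acc(K)$ of uncountable cofinality such that both $C_\delta$ and $(K \cap \delta) \setminus C_\delta$ are unbounded in $\delta$.
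\end{definition}

\begin{lemma} \label{lem: free}
Let $(C_\delta)_{\delta \in E}$ be a system and $Y_\delta := \nacc(C_\delta)$. For every $\beta < \kappa$ there is a thin set $D_\beta$ such that $Y_\delta \setminus D_\beta$ is bounded in $\delta$ for all $\delta \in E$ with $\delta \leq \beta$.
\end{lemma}

\begin{proof}
We use induction on $\beta$. Let $D_0 := \emptyset$. For $\beta > 0$ outside $\acc(E)$, let $D_\beta := D_{\sup(E \cap \beta)}$.

Now let $\beta \in \acc(E)$. If $\beta$ is inaccessible, put $c := C_\beta$. If $\beta$ is singular, let $c \subseteq E$ be a club in $\beta$ with $\otp(c) = \cf(\beta) < \min(c)$. For $\alpha \in \nacc(c)$ write $\alpha^- := \sup(c \cap \alpha)$. By Fact \ref{fact: thin}, with the ordinals $\alpha^-$ as indices, the set
\[
D := Y_\beta \cup \bigcup_{\alpha \in \nacc(c)} \big(D_\alpha \setminus (\alpha^- + 1)\big)
\]
is thin. It works for $\delta = \beta$. It also works for every $\delta \in (E \cap \beta) \setminus \acc(c)$, since such a $\delta$ lies in some interval $(\alpha^-, \alpha]$. It remains to deal with $\delta \in \acc(c)$.
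\begin{itemize}
\item If $\beta$ is inaccessible, then $Y_\delta = Y_\beta \cap \delta$ for these $\delta$, so $D_\beta := D$ works.
\item If $\beta$ is singular, let $D_\beta := D \cup \bigcup_{\delta \in \acc(c)} (Y_\delta \setminus \min(c))$. This set is thin by Fact \ref{fact: thin}, with the ordinals $\otp(c \cap \delta) < \min(c)$ as indices. \qedhere
\end{itemize}
\end{proof}

The following is a version of Shelah's club guessing argument, in the form given by Brodsky and Rinot \cite{br}.

\begin{lemma} \label{lem: guessing}
If there is a nontrivial system on $E$, then there is a system $(C'_\delta)_{\delta \in K}$ on a club $K \subseteq E$ with the following property: for every club $C$ there is a $\delta \in K$ such that $C \cap \nacc(C'_\delta)$ is unbounded in $\delta$.
\end{lemma}

\begin{proof}
Let $(C_\delta)_{\delta \in E}$ be nontrivial. For a club $K \subseteq E$ and $\delta \in K$ put
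\[
C^K_\delta := \{\sup(K \cap \alpha) : \alpha \in C_\delta,\ \alpha > \min(K)\}.
\]
Suppose that $\varepsilon < \delta$ is a limit of elements of $C^K_\delta$. Then $\varepsilon \in \acc(K)$, and the elements of $C^K_\delta \cap \varepsilon$ are exactly those arising from ordinals $\alpha \in C_\delta \cap \varepsilon$. So $\varepsilon \in \acc(C_\delta)$ and $\varepsilon \in C^K_\delta$. It follows that $(C^K_\delta)_{\delta \in K}$ is a system on $K$.

Assume that none of these systems has the desired property. Then there are clubs $E = K_0 \supseteq K_1 \supseteq \cdots$ such that $K_{n+1} \cap \nacc(C^{K_n}_\delta)$ is bounded in $\delta$ for all $n$ and all $\delta \in K_n$. Let $\delta$ witness nontriviality for $K := \bigcap_n K_n$. Since $\cf(\delta) > \omega$, we can pick $\varepsilon \in (K \cap \delta) \setminus C_\delta$ above all these countably many bounds. Let $\alpha := \min(C_\delta \setminus \varepsilon) > \varepsilon$.

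The ordinals $\sup(K_n \cap \alpha) \geq \varepsilon$ are non-increasing. So for some $n$,
\[
\zeta := \sup(K_n \cap \alpha) = \sup(K_{n+1} \cap \alpha) \in K_{n+1} \cap C^{K_n}_\delta.
\]
All smaller elements of $C^{K_n}_\delta$ are at most $\sup(C_\delta \cap \varepsilon) < \varepsilon \leq \zeta$. Hence $\zeta \in \nacc(C^{K_n}_\delta)$, contradicting the choice of $\varepsilon$.
\end{proof}

The linear order in the next proof is borrowed from the combinatorial proof of Silver's theorem \cite{bp}.

\begin{lemma} \label{lem: gch}
If there is a nontrivial system on a club $E$, and $|2^\delta| = \delta^+$ for all $\delta \in E$, then BC($\kappa$) fails.
\end{lemma}

\begin{proof}
By Lemma \ref{lem: b} we may assume $\bk > \kappa^+$, so that $|2^\kappa| > \kappa^+$. Take $(C'_\delta)_{\delta \in K}$ from Lemma \ref{lem: guessing}, put $Y_\delta := \nacc(C'_\delta)$, and let $(D_\beta)_{\beta < \kappa}$ be given by Lemma \ref{lem: free} for this system. The family
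\[
\mathcal{J} := \{S \subseteq \kappa : \exists C \text{ club } \forall \delta \in K:\ S \cap C \cap Y_\delta \text{ is bounded in } \delta\}
\]
is a proper ideal containing all nonstationary sets. Let $U$ be an ultrafilter on $\kappa$ disjoint from $\mathcal{J}$.

For $\delta \in K$ fix a well-ordering $<_\delta$ of $2^\delta$ of type $\delta^+$. Order $2^\kappa$ linearly by letting $x < y$ iff $\{\delta \in K : x \res \delta <_\delta y \res \delta\} \in U$. A linear order in which every point has at most $\kappa$ predecessors has size at most $\kappa^+$. So there are a $y$ and a set $X$ of $\kappa^+$ many predecessors of $y$. For $\delta \in K$ let $A_\delta := \{\eta \in 2^\delta : \eta <_\delta y \res \delta\}$. Then $|A_\delta| \leq \delta$, and for every $x \in X$,
\[
S_x := \{\delta \in K : x \res \delta \in A_\delta\} \notin \mathcal{J}.
\]

Let $C$ be a club. For $x \in X$ and $\alpha < \kappa$ there is a $\delta = g_x(\alpha) \in K$ such that $(S_x \cap C \cap Y_\delta) \setminus (\alpha+1)$ is unbounded in $\delta$. For every $\beta \geq g_x(\alpha)$, the set $D_\beta$ then meets $S_x \cap C$ above $\alpha$. Choose $g \in \kappa^\kappa$ with $g_x \leq^* g$ for all $x \in X$. The set
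\[
D := C \cap \bigcup_{\alpha < \kappa} \big(D_{g(\alpha)} \setminus (\alpha+1)\big)
\]
is thin by Fact \ref{fact: thin}(b), and it meets every $S_x$. By Lemma \ref{lem: criterion}, $X \in \SN$.
\end{proof}

It remains to find nontrivial systems. The second construction below is a coarse version of an idea of Schimmerling \cite{schimmerling} and needs no fine structure.

\begin{lemma} \label{lem: systems}
Under either of the following assumptions, every club contains a club that carries a nontrivial system.
\begin{enumerate}[(a)]
\item $\kappa$ is not Mahlo.
\item $\kappa$ is Mahlo, $(\kappa^+)^L < \kappa^+$, and $0^\sharp$ does not exist.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $E$ be a subclub consisting of singular strong limit cardinals. For $\delta \in \acc(E)$ let $C_\delta \subseteq E$ be a club in $\delta$ of order type $\cf(\delta)$, and let $C_\delta := \emptyset$ otherwise. For a club $K \subseteq E$, the $(\omega_1 \cdot \omega_1)$-th element of $K$ witnesses nontriviality.

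(b) Let $\lambda := (\kappa^+)^L$. Choose a continuous increasing chain $(M_i)_{i<\kappa}$ of elementary submodels of $H(\kappa^+)$ of size less than $\kappa$ such that $\kappa, L_\lambda \in M_0$, ${}^\omega M_i \subseteq M_{i+1}$ and $L_\lambda \subseteq \bigcup_i M_i$. Let $E$ be a subclub of the given club consisting of uncountable strong limit cardinals $\delta$ with $M_\delta \cap \kappa = \delta = |M_\delta|$. For $\delta \in E$ let
\[
\pi_\delta : L_{\lambda_\delta} \to L_\lambda
\]
be the inverse of the transitive collapse of $M_\delta \cap L_\lambda$. For $\varepsilon < \delta$ in $E$ let $\pi_{\varepsilon, \delta} := \pi_\delta^{-1} \circ \pi_\varepsilon$. We have $\pi_\delta(\delta) = \kappa$, so $\delta$ is the largest cardinal of $L_{\lambda_\delta}$ and $\lambda_\delta \leq (\delta^+)^L$. Call $\delta$ \emph{good} if $\lambda_\delta < (\delta^+)^L$.

Every inaccessible $\delta \in E$ is good. Otherwise $W := \{a \in \mathcal{P}(\delta) \cap L : \delta \in \pi_\delta(a)\}$ is a normal $L$-ultrafilter on $\delta$. Given $a_n \in W$ for $n<\omega$, the set $\bigcap_n \pi_\delta(a_n)$ is nonempty and belongs to $M_\delta$, since ${}^\omega M_\delta \subseteq M_\delta$. It therefore has an element below $\delta$, which lies in all $a_n$. So the ultrapower of $L$ by $W$ is well-founded, contradicting Fact \ref{fact: sharp}(b).

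If $\delta$ is not good, let $C_\delta := \emptyset$. If $\delta$ is good, let $\beta_\delta$ be the least limit ordinal such that $L_{\beta_\delta}$ contains a surjection from $\delta$ onto $L_{\lambda_\delta}$, and let $N_\delta := (L_{\beta_\delta}, \in, \delta, \lambda_\delta)$. Write $h_\delta(\varepsilon)$ for the elementary substructure of $N_\delta$ consisting of the elements definable from ordinals below $\varepsilon$. Put
\[
C_\delta := \{\varepsilon \in E \cap \delta : h_\delta(\varepsilon) \cap L_{\lambda_\delta} = \ran(\pi_{\varepsilon, \delta})\}.
\]
Both sides of this equation are increasing and continuous in $\varepsilon$, so $C_\delta$ is closed. Also $L_{\lambda_\delta} \subseteq h_\delta(\delta)$, because the $<_L$-least surjection is definable. Hence for inaccessible $\delta \in \acc(E)$, both sides form filtrations of $L_{\lambda_\delta}$ into sets of size less than $\delta$, and $C_\delta$ is unbounded.

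Let $\varepsilon \in C_\delta$, and let $k_{\varepsilon, \delta}$ be the inverse of the transitive collapse of $h_\delta(\varepsilon)$. It extends $\pi_{\varepsilon, \delta}$, so it maps $\varepsilon$ to $\delta$ and $\lambda_\varepsilon$ to $\lambda_\delta$. By condensation its domain is a limit level of $L$. By elementarity this is the first limit level containing a surjection from $\varepsilon$ onto $L_{\lambda_\varepsilon}$. Thus $\varepsilon$ is good and $k_{\varepsilon, \delta} : N_\varepsilon \to N_\delta$ is elementary. For $\zeta \in E \cap \varepsilon$, it maps $h_\varepsilon(\zeta)$ onto $h_\delta(\zeta)$ and $\ran(\pi_{\zeta, \varepsilon})$ onto $\ran(\pi_{\zeta, \delta})$. Therefore $C_\varepsilon = C_\delta \cap \varepsilon$, and $k_{\varepsilon, \delta} \circ k_{\zeta, \varepsilon} = k_{\zeta, \delta}$ for $\zeta \in C_\varepsilon$. In particular, $(C_\delta)_{\delta \in E}$ is a system.

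Suppose that a club $K \subseteq E$ refutes nontriviality. Then $(K \cap \gamma) \setminus C_\gamma$ is bounded in $\gamma$ for every inaccessible $\gamma \in \acc(K)$. Since $\kappa$ is Mahlo, Fodor's lemma lets us remove an initial segment of $K$ so that $K \cap \gamma \subseteq C_\gamma$ for unboundedly many $\gamma$. It follows that $\varepsilon \in C_\delta$ for all $\varepsilon < \delta$ in $K$. The direct limit of $(N_\delta, k_{\varepsilon, \delta})_{\varepsilon < \delta \in K}$ is well-founded, as $\cf(\kappa) > \omega$, so it is isomorphic to a level of $L$. Because $k_{\varepsilon, \delta}$ extends $\pi_{\varepsilon, \delta}$, the two constants are interpreted in this level as $\kappa$ and $\lambda$. So $L$ contains a surjection from $\kappa$ onto $L_\lambda$, which is absurd.
\end{proof}

\begin{theorem} \label{th: lower bound}
Let $\kappa$ be inaccessible and assume BC($\kappa$).
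\begin{enumerate}[(a)]
\item If $\kappa$ is not Mahlo, then $|2^\delta| > \delta^+$ for stationarily many singular strong limit cardinals $\delta < \kappa$.
\item If $0^\sharp$ does not exist, then $\kappa$ is Mahlo but not weakly compact, $\kappa^+$ is inaccessible in $L$, and $|2^\delta| > \delta^+$ for stationarily many inaccessible $\delta < \kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) follows from Lemma \ref{lem: systems}(a) and Lemma \ref{lem: gch}.

For (b), $\kappa$ is Mahlo by part (a) and Fact \ref{fact: sharp}(a). By Lemma \ref{lem: successor}, $\kappa^+$ is inaccessible in $L$. In particular $(\kappa^+)^L < \kappa^+$, so $\kappa$ is not weakly compact by Fact \ref{fact: sharp}(b). By Lemma \ref{lem: systems}(b) and Lemma \ref{lem: gch}, stationarily many strong limit cardinals $\delta < \kappa$ satisfy $|2^\delta| > \delta^+$. They are inaccessible by Fact \ref{fact: sharp}(a).
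\end{proof}

\begin{corollary}
If BC($\kappa$) holds for an inaccessible $\kappa$, then in $L$ the cardinal $\kappa$ is Mahlo and there is an inaccessible cardinal above it. Moreover, BC($\kappa$) fails in every forcing extension of $L$ in which $\kappa$ is inaccessible and which has no new bounded subsets of $\kappa$.
\end{corollary}

\begin{proof}
If $0^\sharp$ exists, then every uncountable cardinal is Mahlo in $L$. Otherwise the first assertion follows from Theorem \ref{th: lower bound}(b). In an extension as in the second assertion, $0^\sharp$ does not exist and GCH holds below $\kappa$, so Theorem \ref{th: lower bound}(b) applies again.
\end{proof}

Two questions remain. Does BC($\kappa$) for an inaccessible $\kappa$ always imply the existence of $0^\sharp$, and what is its exact consistency strength? Can BC($\kappa$) hold at the least inaccessible cardinal?

\end{document}
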